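# Brittle fracture in every dimension: partial regularity and quasistatic evolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension, the crack of a minimizer of the Griffith energy of linear elasticity is a Hölder-differentiable hypersurface outside a closed set of dimension less than $n-1$. We also prove that Francfort–Marigo quasistatic crack evolutions exist in linear elasticity in every dimension. Both results were known only in the plane. They follow from a new logarithmic Korn inequality, which allows the holes in a crack to be closed by cutting along level sets of the displacement.

## 1. Results

Let $n\ge2$, $\mathcal H=\mathcal H^{n-1}$ and $e(u)=(\nabla u+\nabla u^T)/2$. Let $Q$ be any positive definite quadratic form on symmetric matrices. A *rigid motion* is an affine map with skew-symmetric gradient.

A *pair* in an open set $\Omega\subset\mathbb R^n$ consists of a relatively closed set $K$ and a map $u\in H^1_{\rm loc}(\Omega\setminus K;\mathbb R^n)$ with locally finite Griffith energy
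$$G(u,K;A)=\int_{A\setminus K}Q(e(u))\,dx+\mathcal H(K\cap A).$$
Fix $\alpha\in(0,1)$ and $h(r)=h_0r^\alpha$ with $h_0\ge0$. A pair with $K=\operatorname{spt}(\mathcal H\llcorner K)$ is an *almost-minimizer* if
$$G(u,K;B)\le G(v,L;B)+h(r)r^{n-1}$$
for every ball $B\Subset\Omega$ of radius $r$ and every pair $(v,L)$ that agrees with $(u,K)$ outside $B$. It is a *minimizer* if $h_0=0$. Weak minimizers in $GSBD^2$ give such pairs [CCI, FLS2].

**Theorem A.** *There is $\vartheta=\vartheta(n,Q,\alpha)>0$ such that every almost-minimizer has a relatively closed set $\Sigma\subset K$ with $\dim_H\Sigma\le n-1-\vartheta$ for which $K\setminus\Sigma$ is an embedded $C^{1,\alpha/2}$ hypersurface. For minimizers, $e(u)\in L^p_{\rm loc}(\Omega)$ for some $p=p(n,Q)>2$.*

For the evolution problem, let $\Omega\subset\Omega'$ be bounded Lipschitz domains and $g\in W^{1,1}([0,1];H^1(\Omega';\mathbb R^n))$. Put
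$$\mathcal A=\{v\in GSBD^2(\Omega'):v=0\text{ on }\Omega'\setminus\Omega\},\qquad \|u\|_Q^2=\int_\Omega Q(e(u)),$$
and let $\langle\cdot,\cdot\rangle_Q$ be the associated bilinear form. A *crack* is now a countably rectifiable Borel subset of $\Omega'\cap\overline\Omega$ of finite measure. Inclusions of rectifiable sets are understood up to $\mathcal H$-null sets. We call $(u,\Gamma)$ *stable at time $t$* if $u\in g(t)+\mathcal A$, $J_u\subset\Gamma$, and
$$\|u\|_Q^2\le\|w\|_Q^2+\mathcal H(J_w\setminus\Gamma)\qquad\text{for all }w\in g(t)+\mathcal A.$$

**Theorem B.** *Let $(u_0,\Gamma_0)$ be stable at time $0$. There is an evolution $(u(t),\Gamma(t))$, $t\in[0,1]$, starting from it, such that $\Gamma(t)$ increases, $(u(t),\Gamma(t))$ is stable at every time $t$, and $\mathcal E(t)=\|u(t)\|_Q^2+\mathcal H(\Gamma(t))$ satisfies*
$$\mathcal E(t)=\mathcal E(0)+2\int_0^t\langle u(s),\dot g(s)\rangle_Q\,ds.$$

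Both theorems rest on the following inequality.

**Theorem C.** *If $q_0\subset\mathbb R^n$ is an open cube of side $r$ and $u\in GSBD^2(q_0)$, then*
$$\int_{q_0}\frac{|\nabla u|}{\sqrt r+|u|}\,dx\le C_n\Big(r^{n-1}+\mathcal H(J_u)+\int_{q_0}|e(u)|^2\Big).$$

### Previous results

In the plane, partial regularity was proved for connected cracks by Babadjian, Iurlano and Lemenant [BIL]. Friedrich, Labourie and Stinson [FLS1, FLS3] removed the connectedness assumption and obtained the dimension bound. For $n\ge3$, Labourie and Lemenant [LL] proved $\varepsilon$-regularity assuming that the crack separates the ball, and Labourie [L] proved uniform rectifiability. Partial regularity for $n\ge3$ is stated as open in [LLN] (November 2026).

The evolution model is due to Francfort and Marigo [FM]. Existence without restrictions on the crack was proved for antiplane shear [FL], for finite elasticity [DFT], and for planar linear elasticity by Friedrich and Solombrino [FS].

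The common obstacle is the lack of a coarea formula for $e(u)$. The planar results [FLS1, FS] overcome it through Friedrich's piecewise Korn inequality [F], which is available only for $n=2$. Theorem C replaces that inequality here. Theorems A and B are new for every $n\ge3$.

### Method

The guiding idea comes from Kriventsov's work on thermal insulation [K]. Where the jump is large, one cuts along level sets to make the discontinuity set separate at a lower-order cost, and then deforms the two sides independently. The normalized jump improves at smaller scales, and a blow-up removes any smallness assumption on the bulk energy. For the Mumford–Shah functional, filling holes with level sets goes back to David and Semmes; see [D]. Theorem C makes this strategy available in elasticity.

We also use De Giorgi's harmonic approximation scheme (compare [AFP, Chapter 8]), porosity arguments of David, Rigot and De Philippis–Figalli [D, DF], and the evolution schemes of [FL, DFT].

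### Quoted facts

Besides the standard theory of $BV$ functions [AFP] and Korn's inequality, we use the following.

**(F1)** [DM]. Let $u\in GSBD^2$.

- $J_u$ is countably rectifiable, and $u$ has finite one-sided traces a.e. on every rectifiable set.
- For each direction $\xi$, on a.e. line parallel to $\xi$, the function $u\cdot\xi$ is locally absolutely continuous off $J_u$, with derivative $e(u)\xi\cdot\xi$.
- If $E$ has finite perimeter, then $u1_E\in GSBD^2$, with jump set in $J_u\cup\partial^*E$.

A pair of finite energy has $u\in GSBD^2$ and $J_u\subset K$.

**(F2)** [CCS]. Let $U$ be a bounded Lipschitz domain and $u\in GSBD^2(U)$. There are $v\in H^1(U)$ and $\omega\subset U$ such that $v=u$ off $\omega$ and
$$\|e(v)\|_2\le C\|e(u)\|_2,\qquad \mathcal H(\partial^*\omega)\le C\mathcal H(J_u),\qquad|\omega|\le C\mathcal H(J_u)^{n/(n-1)}.$$
The constant $C=C(U)$ is invariant under similarities. The approximate gradient $\nabla u$ exists a.e.

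**(F3)** [CC]. Suppose $\|e(u_k)\|_2+\mathcal H(J_{u_k})$ is bounded in $\Omega'$. Along a subsequence there are $u\in GSBD^2(\Omega')$ and a set $A$ of finite perimeter with the following properties. On $A$, $|u_k|\to\infty$ a.e. and $u=0$. Off $A$, $u_k\to u$ a.e. and $e(u_k)\rightharpoonup e(u)$ in $L^2$.

**(F4)** [CCI], [FLS2, Theorem 2.3]. For an almost-minimizer, if $B(x,r)\subset\Omega$ and $h(r)$ is below a threshold depending on $n,Q$, then $G(u,K;B(x,r))\le Cr^{n-1}$. If also $x\in K$, then $\mathcal H(K\cap B(x,r))\ge r^{n-1}/C$.

## 2. The logarithmic Korn inequality

The scaling $u\mapsto r^{-1/2}u(r\,\cdot)$ reduces Theorem C to $q_0=(0,1)^n$. Extend $u$ by zero. Cubes $q$ below are open dyadic subcubes of $q_0$, of side $r=r_q$.

### 2.1. Jump sets of bounded density

Put $K=J_u\cup\partial q_0$ and $M=1+\int|e(u)|^2$. Assume first that
$$\mathcal H(K\cap B)\le C_n\rho^{n-1}\quad\text{for every ball $B$ of any radius }\rho.\tag{1}$$
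We prove that $\int|\nabla u|/(1+|u|)\le CM$.

By (F2) and Korn's inequality, each $q$ has a rigid motion $a_q$, with gradient $A_q$, and a set $\omega_q\subset q$ such that
$$\int_{q\setminus\omega_q}\big(r^{-2}|u-a_q|^2+|\nabla u-A_q|^2\big)\le C\int_q|e(u)|^2,\qquad|\omega_q|\le Cr\,\mathcal H(K\cap q).\tag{2}$$
Call $q$ *good* if $|\omega_q|\le|q|/8$. Let $Z_r$ be the union of the sets $\omega_q$ and of the cubes that are not good, over all cubes of side $r$. By (1),
$$|Z_r\cap B(x,\rho)|\le Cr\rho^{n-1}\qquad(\rho\ge r).\tag{3}$$
Fix a dimensional constant $L\ge n$ so large that $|Z_{2r}\cap B(x,Lr)|\le|B(x,Lr)|/16$.

**Step 1: there are few enclosed cubes.** For $x\in q_0$ and $\xi\in S^{n-1}$ set
$$t(x,\xi)=\inf\{t>0:x+t\xi\in K\},\qquad\ell(x,\xi)=t(x,\xi)+t(x,-\xi).$$
Almost every line parallel to $\xi$ meets $K$ in finitely many points, and the integral of their number over all such lines is at most $\mathcal H(K)$. Between two consecutive points, $1/\ell$ has integral one. Hence
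$$\int_{q_0}\frac{dx}{\ell(x,\xi)}\le\mathcal H(K)\le C.\tag{4}$$
The same count gives $|\{x\in q:t(x,\xi)<\delta r\}|\le\delta r\,\mathcal H(K\cap3q)\le|q|/4$ for a small dimensional $\delta$.

Call $q$ *enclosed* if $t\le Lr$ on at least three quarters of $q\times S^{n-1}$. Then $\ell\le2Lr$ on at least half of this product, and $\delta r\le\ell\le2Lr$ on at least a quarter. With $d\xi$ normalized,
$$r^{n-1}\le8L\int_q\int_{S^{n-1}}\frac{1_{\{\delta r\le\ell\le2Lr\}}}{\ell}\,d\xi\,dx.$$
Each $(x,\xi)$ contributes to boundedly many cubes. So (4) gives $\sum_{q\text{ enclosed}}r_q^{n-1}\le C$.

Let $q^*$ be the ball of radius $4Lr$ concentric with $q$. Call $q$ *strained* if $\int_{q^*}|e(u)|^2>r^{n-3/2}$. The sum of $r^{n-1}$ over strained cubes of side $r$ is at most $CMr^{1/2}$. A *root* is a good cube that is enclosed or strained. We have shown that
$$\sum_{R\text{ root}}r_R^{n-1}\le CM.\tag{5}$$

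**Step 2: every other good cube has a parent.** Let $q$ be good and not a root. Since $q_0$ is enclosed, $r\le1/2$. Consider the pairs $(x,y)$ with $x\in q$ and $|y-x|<Lr$.

- At least $1/4$ of them have $[x,y]\cap K=\emptyset$, and hence $y\in q_0$.
- At most $1/8$ have $x\in\omega_q$.
- At most $1/16$ have $y\in Z_{2r}$.

Thus there are a good cube $q'\subset q^*$ of side $2r$ and a set $W\subset(q\setminus\omega_q)\times(q'\setminus\omega_{q'})$, with $|W|\ge cr^{2n}$, whose segments avoid $K$. Call $q'$ the *parent* of $q$.

By skew-symmetry,
$$p(x,y):=(a_q(x)-a_{q'}(y))\cdot(x-y)=(a_q-a_{q'})(y)\cdot(x-y).$$
By (F1), a.e. on $W$,
$$|p|\le Cr\Big(|u-a_q|(x)+|u-a_{q'}|(y)+r\int_0^1|e(u)|(y+s(x-y))\,ds\Big).$$
By (2), and since $q$ is not strained, the mean of $|p|$ on $W$ is at most $Cr^2(r^{-n}\int_{q^*}|e(u)|^2)^{1/2}\le Cr^{5/4}$. For a quadratic polynomial, the mean of its modulus on a fixed proportion of $q^*\times q^*$ controls its supremum there. Therefore
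$$\sup_{q^*}|a_q-a_{q'}|\le Cr^{1/4},\qquad|A_q-A_{q'}|\le Cr^{-3/4}.$$
Following parents, every good cube $q$ reaches a root $R=R(q)$. Summing geometric series gives
$$q\subset CR,\qquad\sup_q|a_q-a_R|\le C,\qquad|A_q-A_R|\le Cr_q^{-3/4},\tag{6}$$
where $CR$ is a fixed dilate of $R$.

**Step 3: summation.** Let $Y_r$ be the union of $Z_r$ with the sets $\{x\in q:|u-a_q|>1\}$ for $r_q=r$. By (2) and (3), $|Y_r|\le CMr$. So for a.e. $x$ there is a largest dyadic $r\le1$ with $x\notin Y_r$. Let $V_r$ be the set of points with this value of $r$. Then $|V_r|\le CMr$.

For $x\in V_r$, let $R(x)$ be the root of the good cube of side $r$ containing $x$. By (2) and (6), $|u(x)-a_{R(x)}(x)|\le C$ and
$$\int_{V_r}|\nabla u-A_{R(x)}|\le CM(r^{1/2}+r^{1/4}).$$
Consequently
$$\int\frac{|\nabla u|}{1+|u|}\le CM+C\sum_{R\text{ root}}\int_{CR}\frac{|A_R|}{1+|a_R|}.$$
A nonzero skew matrix $A$ acts on some invariant two-plane as a rotation multiplied by its operator norm. Hence $|Ax+b|\ge c|A|\operatorname{dist}(x,\Pi)$ for an affine subspace $\Pi$ of codimension two. Each integral in the last sum is therefore at most $C\int_{CR}\operatorname{dist}(x,\Pi)^{-1}\le Cr_R^{n-1}$. Now (5) proves the claim.

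### 2.2. The general case

Call $q$ *heavy* for a function $v$ if $\mathcal H(J_v\cap q)>4nr_q^{n-1}$. To *erase* $q$ is to set $v=0$ on $q$. Erasing a heavy proper subcube lowers $\mathcal H(J_v\cap q_0)$ by at least $2nr_q^{n-1}$. It does not increase $\mathcal H(J_v\cap q')$ for any open dyadic cube $q'$.

Fix a small dyadic $s$ and start with $v=u$. First erase all cubes that are maximal among the heavy cubes of side at most $s$. Their total perimeter is finite, and their total volume is at most $s\mathcal H(J_u)$. Afterwards no cube of side at most $s$ is heavy. Next, for $r=2s,4s,\dots,1/2$ in turn, erase the currently heavy cubes of side $r$. Finally erase $q_0$. The erased cubes satisfy $\sum r_q^{n-1}\le1+\mathcal H(J_u)$.

When a cube $q$ is erased after the first stage, none of its proper subcubes is heavy. So the current function $v1_q$, rescaled, satisfies (1). By §2.1 and $r_q\le1$,
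$$\int_q\frac{|\nabla v|}{1+|v|}\le C\Big(r_q^{n-1}+\int_q|e(v)|^2\Big).$$
Here $v=u$ on the part of $q$ not previously erased, and $v=0$ on the rest. These parts are disjoint and cover $q_0$ apart from the cubes of the first stage. Summing and letting $s\to0$ proves Theorem C. ∎

**Lemma 1 (cutting).** *Let $u\in GSBD^2(q_0)$, where $q_0$ has side $r$. Let $b$ be a rigid motion and $\sqrt r\le t_1<t_2$. For some $t\in(t_1,t_2)$, the set $F=\{|u-b|<t\}$ has finite perimeter and*
$$\mathcal H(q_0\cap\partial^*F\setminus J_u)\le\frac{C}{\log(t_2/t_1)}\Big(r^{n-1}+\mathcal H(J_u)+\int_{q_0}|e(u)|^2\Big).$$

*Proof.* Let $f=\log\max\{t_1,\min\{|u-b|,t_2\}\}$. Apply (F2) in each cube of a grid of side $s$. Let $f_s$ equal $0$ on the exceptional sets $\omega_q$ and $f$ elsewhere. Then $f_s\in SBV$, its jump set lies in $J_u\cup\bigcup\partial^*\omega_q$ by (F1), and $f_s\to f$ in $L^1$ as $s\to0$. Lower semicontinuity on arbitrary open subsets gives $f\in BV$ and
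$$|Df|\le|\nabla f|\,dx+C\|f\|_\infty\,\mathcal H\llcorner J_u.$$
Thus $|Df|(q_0\setminus J_u)\le\int|\nabla f|$, which is bounded by Theorem C applied to $u-b$. The $BV$ coarea formula concludes the proof. ∎

## 3. Epsilon-regularity

In Sections 3 and 4, $(u,K)$ is an almost-minimizer, and constants depend only on $n,Q,\alpha$ unless stated otherwise. We work at scales where (F4) holds.

Let $T(x,r,\nu)$ be the open cylinder with centre $x$, axis $\nu$, radius $r$ and height $2r$. Set $T^\pm=T\cap\{\pm(y-x)\cdot\nu>r/4\}$. Write $T_r=T(0,r,e_n)=D_r\times(-r,r)$ and $\kappa=|D_1|$.

**Theorem 2.** *There is $\varepsilon>0$ with the following property. Let $B(x,nr)\subset\Omega$, $h(r)\le\varepsilon$ and $T=T(x,r,\nu)$. Suppose that*
$$K\cap T\subset\{|(y-x)\cdot\nu|\le\varepsilon r\},\qquad|a^+-a^-|\ge\sqrt r/\varepsilon\ \text{ on }T,$$
*where $a^\pm$ is the $L^2(T^\pm)$-projection of $u$ onto the rigid motions. Then $K\cap T(x,r/8,\nu)$ is a $C^{1,\alpha/2}$ graph over the whole disc. For $z$ in this graph and $t\le r/8$,*
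$$\int_{B(z,t)}|e(u)|^2\le C_*t^{n-1}(t/r)^\alpha.\tag{7}$$

### 3.1. Preparations

We use the following form of Morrey's estimate.

**(M)** *Let $U\subset\Omega\setminus K$ be open and convex, of diameter $d$, and contain a ball of radius $d/100$. Then $|u-a|\le C\sqrt d$ on $U$ for some rigid motion $a$. In particular, $u$ is continuous off $K$.*

Indeed, join a Lebesgue point to the inner ball by overlapping balls in $U$ with geometrically decreasing radii $\rho_j$. By (F4) and the Korn–Poincaré inequality, the approximating rigid motions of consecutive balls differ there by at most $C\sqrt{\rho_j}$. Sum these differences.

**Lemma 3 (gluing).** *Let $V$ be a ball or cylinder with $V\Subset B(x,R)\Subset\Omega$. Let $(v,L)$ be a pair near $\overline V$ with $\mathcal H((K\cup L)\cap\partial V)=0$. Then*
$$G(u,K;V)\le G(v,L;V)+\mathcal H(\partial V\cap\{u\ne v\})+h(R)R^{n-1}.$$

*Proof.* Take a relatively open $O\Subset\partial V\setminus(K\cup L)$ of nearly full measure. Take a cutoff $\zeta$ supported off $K\cup L$ and equal to $1$ near $\overline O$. Let $z=\zeta(u-v)$, and let smooth maps $z_j$ converge to $z$ in $H^1$. Obtain $z'$ by applying $t\mapsto\operatorname{sgn}(t)(|t|-\delta)_+$ to each component of $z_j$.

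For $\delta$ small and then $j$ large, $z'$ is arbitrarily close to $z$ in $H^1$. Also, the closed set $N=\partial V\cap\{|z_j|\ge\delta\}$ has measure at most $\mathcal H(\partial V\cap\{u\ne v\})+o(1)$. Use the competitor equal to $v+z-z'$ in $V$ and to $u$ outside, with closed crack
$$(K\setminus V)\cup(L\cap\overline V)\cup(\partial V\setminus O)\cup N.$$
It equals $u$ near every point of $O\setminus N$, so it is admissible. ∎

A *cut* of $T=T(x,r,\nu)$ is a set $E$ of finite perimeter that contains $T^+$ and misses $T^-$. Define the excess and the size of the holes by
$$X(x,r,\nu)=r^{1-n}G(u,K;T)-\kappa,\qquad\eta(x,r,\nu)=\inf_{E\text{ cut}}r^{1-n}\mathcal H(T\cap\partial^*E\setminus K).$$
For any set $E$ of finite perimeter, with inner normal $\nu_E$, put
$$\sigma_{E,\nu}=Q(e(u))\,dx+\mathcal H\llcorner(K\setminus\partial^*E)+\tfrac12|\nu_E-\nu|^2\,\mathcal H\llcorner\partial^*E.$$
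Since $\frac12|\nu_E-\nu|^2=1-\nu_E\cdot\nu$ and $\nu\cdot D1_E(T)\le\kappa r^{n-1}$,
$$r^{n-1}X(x,r,\nu)+\mathcal H(T\cap\partial^*E\setminus K)\le\sigma_{E,\nu}(T).\tag{8}$$
Equality holds if $E$ contains a neighbourhood of the top of $T$ and misses a neighbourhood of its bottom.

**Lemma 4.** *Let $E$ be a cut of $T_1$, and suppose that $m=\sigma_{E,e_n}(T_1)+\mathcal H(T_1\cap\partial^*E\setminus K)$ is sufficiently small.*

*(a) There is a $1$-Lipschitz $f:D_1\to[-\frac14,\frac14]$ such that, within $T_1$,*
$$\mathcal H(\partial^*E\,\triangle\operatorname{gr}f)+\mathcal H(K\,\triangle\operatorname{gr}f)+\int_{D_1}|\nabla f|^2\le Cm.$$

*(b) There are $v^\pm\in H^1(T_{3/4})$ and rigid motions $b^\pm$ with $\|v^\pm-b^\pm\|_{H^1}^2\le Cm$. The function $v$ equal to $v^+$ above $\operatorname{gr}f$ and to $v^-$ below it satisfies $|T_{3/4}\cap\{u\ne v\}|\le Cm^{n/(n-1)}$.*

*Proof.* (a) Let $\bar\sigma$ and $P$ be the projections onto $D_1$ of $\sigma_{E,e_n}\llcorner T_1$ and $\mathcal H\llcorner(\partial^*E\cap T_1)$. Then $P(A)\le|A|+\bar\sigma(A)$. The function $\phi(z)=1-\int_{-1}^11_E(z,t)\,dt$ satisfies $|D\phi|(A)\le(2\bar\sigma(A)P(A))^{1/2}$.

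Let $S$ be the set where the maximal function of $\bar\sigma$ is at most a small dimensional constant $\theta$. Then $|D_1\setminus S|\le Cm$. On $S$ the maximal function of $D\phi$ is at most $2\sqrt\theta$. So $\phi$ agrees a.e. on $S$ with a $1$-Lipschitz function $f$, which we may take bounded by $1/4$.

For $A\subset S$ we have $P(A)\le(1+\theta)|A|$. Hence a.e. vertical line over $S$ meets $\partial^*E$ exactly once, and over $S$ the sets $\partial^*E$ and $\operatorname{gr}f$ agree up to a null set. In particular, $\int_S(\sqrt{1+|\nabla f|^2}-1)\le m$. Over $D_1\setminus S$ both sets have measure at most $Cm$. This proves (a).

(b) We treat the upper side. For $x\in T_{3/4}$ above the graph, put $s(x)=(x_n-f(x'))/100$. The ball $B(x,10s(x))$ lies in $T_1$ and above the graph. Call $x$ *bad* if this ball contains more than $\theta's(x)^{n-1}$ of the measure of $K$, where $\theta'$ is a small constant. Set
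$$\tilde f(z)=\max\Big\{f(z),\ \sup_{x\text{ bad}}(x_n-2|z-x'|)\Big\}.$$
The region between the two graphs is covered by the balls $B(x,300s(x))$ with $x$ bad. By Vitali's lemma and (a), its volume is at most $Cm^{n/(n-1)}$. The function $\tilde f$ is $2$-Lipschitz, and $\tilde f\le1/2$ for small $m$.

The domain $U=T_{3/4}\cap\{y_n>\tilde f(y')\}$ contains no bad point. Cover it by balls $B_i=B(x_i,s_i)$, with $x_i\in U$ and $s_i=s(x_i)$, such that the balls $10B_i$ have bounded overlap. Take a partition of unity $\phi_i$ on $U$, supported in $2B_i$, with $|\nabla\phi_i|\le C/s_i$. Apply (F2) in $10B_i$ to obtain $v_i$ and $\omega_i$. Then $\sum|\omega_i|\le Cm^{n/(n-1)}$.

If $2B_i$ meets $2B_j$, then $2B_i\subset10B_j$, and $v_i=v_j$ on half of $2B_i$ when $\theta'$ is small. The Korn–Poincaré inequality gives
$$\|v_i-v_j\|_{L^2(2B_i)}\le Cs_i\|e(u)\|_{L^2(10B_i\cup10B_j)}.$$
Hence $v^+=\sum\phi_iv_i$ satisfies $\int_U|e(v^+)|^2\le Cm$. The domains $U$ are uniformly bi-Lipschitz images of a cylinder, so their Korn and extension constants are uniform. Subtract a rigid motion and extend to $T_{3/4}$. ∎

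By Lemma 4(a) and (F4), inside $T_{3/4}$ each of $K$ and $\operatorname{gr}f$ lies within $Cm^{1/(n-1)}$ of the other. Also $\operatorname{osc}f\to0$ as $m\to0$. Together with (8), this gives the following.

**(Flat)** *For every $\beta>0$, if $x\in K$, $B(x,nr)\subset\Omega$ and $(X+\eta)(x,r,\nu)+h(r)$ is small enough, then inside $T(x,3r/4,\nu)$ each of $K$ and $x+\nu^\perp$ lies within $\beta r$ of the other.*

### 3.2. Decay of the excess

**Lemma 5.** *Let $(u_k,K_k)$ be almost-minimizers in $B(0,n)$. Let $E_k$ be cuts of $T_1$ and $\sigma_k=\sigma_{E_k,e_n}$. Suppose that*
$$h_k(1)+\mathcal H(T_1\cap\partial^*E_k\setminus K_k)=o(\varepsilon_k^2).$$
*Then the following hold along a subsequence.*

*(I) If $\varepsilon_k=1$ and $K_k\cap T_1\subset\{|y_n|\le\beta_k\}$ with $\beta_k\to0$, then $\sigma_k\rightharpoonup\sigma$ with $\sigma\le C\,dx$ in $T_{1/2}$.*

*(II) If $\varepsilon_k\to0$, $0\in K_k$ and $\sigma_k(T_1)\le2\varepsilon_k^2$, there are unit vectors $\nu_k$ with $|\nu_k-e_n|\le C\varepsilon_k$ and*
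$$\limsup_k\varepsilon_k^{-2}\sigma_{E_k,\nu_k}(B(0,t))\le Ct^n\qquad(t<1/2).$$

*Proof.* In case (II), take $f_k,v_k^\pm,b_k^\pm,v_k$ from Lemma 4. Since $0\in K_k$, we have $f_k\to0$ uniformly. In case (I), take $f_k=0$, and obtain $v_k^\pm,b_k^\pm$ by Korn's inequality and extension from $T_{3/4}\cap\{\pm y_n>\beta_k\}$. In both cases $|T_{3/4}\cap\{u_k\ne v_k\}|=o(\varepsilon_k^2)$.

Let $c_k$ be the mean of $f_k$. Along a subsequence,
$$w_k^\pm=\frac{v_k^\pm-b_k^\pm}{\varepsilon_k}\rightharpoonup w^\pm,\qquad\gamma_k=\frac{f_k-c_k}{\varepsilon_k}\rightharpoonup\gamma$$
in $H^1$, and $\varepsilon_k^{-2}\sigma_k\rightharpoonup\sigma$ as measures. Let $\pi=\{y_n=0\}$, let $w=w^\pm$ on $\{\pm y_n>0\}$, and put
$$\mu[w,\gamma]=Q(e(w))\,dx+\tfrac12|\nabla\gamma|^2\,\mathcal H\llcorner\pi.$$

*Lower bound.* Since $\varepsilon_k^{-1}e(u_k)1_{\{u_k=v_k\}}\rightharpoonup e(w)$, we have $\sigma\ge Q(e(w))\,dx$.

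In case (II), $\partial^*E_k$ agrees with the upward oriented graph of $f_k$ except on a set of measure $O(\varepsilon_k^2)$. Hence
$$\mathcal H\llcorner\partial^*E_k\rightharpoonup\mathcal H\llcorner\pi,\qquad\frac{\nu_{E_k}-e_n}{\varepsilon_k}\,\mathcal H\llcorner\partial^*E_k\rightharpoonup(-\nabla\gamma,0)\,\mathcal H\llcorner\pi.\tag{9}$$
The Cauchy–Schwarz inequality then gives $\sigma\ge\frac12|\nabla\gamma|^2\mathcal H\llcorner\pi$. In case (I), $\gamma=0$. So in both cases $\sigma\ge\mu[w,\gamma]$ on $T_{3/4}$.

*Upper bound.* Pass to a further subsequence and choose $\rho\in(5/8,3/4)$ with $\mathcal H(\partial T_\rho\cap\{u_k\ne v_k\})=o(\varepsilon_k^2)$. We may also require that $\partial T_\rho$ be null for $\sigma$, for every $\mathcal H\llcorner K_k$, and for the weak limits of $|\nabla w_k^\pm|^2dx$ and $|\nabla\gamma_k|^2\mathcal H\llcorner\pi$.

Let $\tilde w^\pm-w^\pm\in C_c^\infty(T_\rho)$ and $\tilde\gamma-\gamma\in C_c^\infty(D_\rho)$. Choose smooth $\tilde\gamma_k\to\tilde\gamma$ in $H^1$ with $\varepsilon_k\|\tilde\gamma_k\|_\infty\to0$. In case (I), take $\tilde\gamma_k=\tilde\gamma=0$. Let $\phi\in C_c^\infty(T_\rho)$ and $\psi\in C_c^\infty(D_\rho)$ be cutoffs equal to $1$ outside thin boundary layers, on which the perturbations vanish.

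Apply Lemma 3 in $T_\rho$. As crack use the graph of
$$c_k+\varepsilon_k(\psi\tilde\gamma_k+(1-\psi)\gamma_k),$$
and on its two sides use the displacements
$$b_k^\pm+\varepsilon_k(\phi\tilde w^\pm+(1-\phi)w_k^\pm).$$
Subtract $|D_\rho|$, divide by $\varepsilon_k^2$, and use equality in (8) together with $\sqrt{1+t^2}\le1+t^2/2$. Terms containing derivatives of the cutoffs vanish as $k\to\infty$, by strong $L^2$ convergence. The remaining contribution of the layers vanishes as they shrink, by the choice of $\rho$. We obtain
$$\sigma(T_\rho)\le\mu[\tilde w,\tilde\gamma](T_\rho).$$

*Conclusion.* It follows that $\sigma=\mu[w,\gamma]$ on $T_\rho$ and that $\gamma$ is harmonic. Moreover, $w^\pm$ solve the constant-coefficient elasticity system in the two half-cylinders, with zero traction on $\pi$. Standard estimates up to a flat boundary give $|e(w)|+|\nabla\gamma|+|\nabla^2\gamma|\le C$ in $T_{1/2}$. This proves (I).

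For (II), let $\nu_k$ be the unit vector in the direction $(-\varepsilon_k\nabla\gamma(0),1)$. Expanding the square and using (9),
$$\varepsilon_k^{-2}\sigma_{E_k,\nu_k}\rightharpoonup Q(e(w))\,dx+\tfrac12|\nabla\gamma-\nabla\gamma(0)|^2\,\mathcal H\llcorner\pi$$
in $T_\rho$. This measure gives mass at most $Ct^n$ to $\overline B(0,t)$. ∎

**Corollary 6.** *There are $\tau,\delta\in(0,1/100)$ with the following property. Suppose $x\in K$, $B(x,nr)\subset\Omega$, $0<\lambda\le\delta$, and*
$$X(x,r,\nu)\le\lambda,\qquad\eta(x,r,\nu)+h(r)\le\delta\lambda.$$
*Then $X(x,\tau r,\nu')\le\tau^\alpha\lambda$ for some $\nu'$ with $|\nu'-\nu|\le C\sqrt\lambda$.*

*Proof.* Fix $\tau$ with $2^nC\tau<\tau^\alpha$, where $C$ comes from Lemma 5. If the assertion fails for every $\delta=1/k$, rescale and apply Lemma 5(II) with $\varepsilon_k^2=\lambda_k$. By (8), $X(0,\tau,\nu_k)\le\tau^{1-n}\sigma_{E_k,\nu_k}(B(0,2\tau))<\tau^\alpha\lambda_k$ for large $k$, a contradiction. ∎

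### 3.3. Proof of Theorem 2

Normalize $T=T_1$ and put $\beta=\tau/100$. We choose $\lambda$, then $s$, then $\varepsilon$, each sufficiently small. By (M),
$$|u-a^\pm|\le C\quad\text{on }U_{-1}^\pm:=T_1\cap\{\pm y_n>\varepsilon\}.$$
Let $C_1\ge1$ be a constant, fixed in Step 1 independently of $\lambda,s,\varepsilon$. For each cylinder $T'\subset T_1$ considered below,
$$|u-a^\pm|\le C_1\text{ on }(T')^\pm\quad\Longrightarrow\quad\eta(T')\le C/\log(1/\varepsilon).\tag{10}$$
Indeed, apply Lemma 1 and (F4) in the circumscribed cube, with $b=a^+$, $t_1=2C_1$ and $t_2=1/(2\varepsilon)$. The resulting set is a cut of $T'$.

In particular, $\eta(T_1)\to0$ as $\varepsilon\to0$. By Lemma 5(I), (8) and a contradiction argument, we may arrange that
$$X(x,s,e_n)\le Cs\le\lambda\qquad\text{for all }x\in K\cap T_{1/4}.$$

**Step 1: flatness persists.** Fix such an $x$ and put $r_j=s\tau^j$. We construct $\nu_j$, with $\nu_0=e_n$, such that the cylinders $P_j=T(x,r_j,\nu_j)$ satisfy
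$$X(x,r_j,\nu_j)\le\lambda,\qquad|u-a^\pm|\le C_1\text{ on }P_j^\pm.\tag{11}$$
This holds for $j=0$. Suppose it holds up to $j$. By (10), both (Flat) and Corollary 6 apply at all indices $i\le j$. The corollary gives $\nu_{j+1}$, with $|\nu_{j+1}-\nu_j|\le1/100$, and the first inequality in (11).

By (Flat), the convex sets
$$U_i^\pm=T(x,3r_i/4,\nu_i)\cap\{\pm(y-x)\cdot\nu_i>\beta r_i\}$$
avoid $K$. They contain $P_{i+1}^\pm$, and $U_i^\pm\cap U_{i-1}^\pm$ contains a ball of radius $r_i/4$.

Let $a_i^\pm$ be the rigid motions given by (M) on $U_i^\pm$, with $a_{-1}^\pm=a^\pm$ and $r_{-1}=1$. Then $|a_i^\pm-a_{i-1}^\pm|\le C\sqrt{r_{i-1}}$ on the common ball, and hence on $B(x,2r_i)$. Summing gives
$$|u-a^\pm|\le C_1\quad\text{on }U_j^\pm,\tag{12}$$
with $C_1$ independent of $j,\lambda,s,\varepsilon$. This completes the induction.

**Step 2: the crack has no holes.** We claim that every $y\in T_{1/5}\setminus K$ satisfies $|u-a^+|(y)\le C_1$ or $|u-a^-|(y)\le C_1$. This is known if $|y_n|>\varepsilon$.

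Otherwise $d=\operatorname{dist}(y,K)\le s/2$, because the projection of $K\cap T_1$ misses at most $\eta(T_1)$ of the measure of $D_1$. Take a nearest point $x\in K\cap T_{1/4}$, and $j$ with $r_{j+1}/2<d\le r_j/2$. By (Flat), the distance from $y$ to $x+\nu_j^\perp$ is at least $d-\beta r_j>\beta r_j$. Thus $y\in U_j^+\cup U_j^-$, and (12) proves the claim.

Since $u$ is continuous off $K$ and $|a^+-a^-|\ge1/\varepsilon>3C_1$, the set
$$E=\{y\in T_{1/5}\setminus K:|u-a^+|(y)\le C_1\}$$
is open and closed in $T_{1/5}\setminus K$. Therefore $\partial E\cap T_{1/5}\subset K$, and $E$ has finite perimeter.

**Step 3: power decay.** Repeat Step 1 for $x\in K\cap T_{1/6}$. Now the second condition in (11) makes $E$ a cut of $P_j$, so $\eta(P_j)=0$. Also $h(r_j)\le\delta\lambda\tau^{j\alpha}$. We can therefore use Corollary 6 with $\lambda\tau^{j\alpha}$ at step $j$. By equality in (8),
$$\sigma_{E,\nu_j}(P_j)\le\lambda\tau^{j\alpha}r_j^{n-1},\qquad|\nu_{j+1}-\nu_j|\le C\sqrt\lambda\,\tau^{j\alpha/2}.\tag{13}$$
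In particular, $|\nu_j-e_n|\le1/100$ for all $j$.

Let $x,y\in K\cap T_{1/6}$. If $r_{j+1}/2<|x-y|\le r_j/2$, then (Flat) gives $|x_n-y_n|\le|x-y|/10$. The same bound holds if $|x-y|>s/2$, since $|x_n-y_n|\le2\varepsilon$. By Step 2, every vertical segment across $T_{1/6}$ meets $K$. So $K\cap T_{1/6}$ is the graph of a Lipschitz function $f$, and $E$ is its epigraph there.

By (13) and Campanato's criterion, $\nabla f\in C^{\alpha/2}(D_{1/8})$. Estimate (7) follows from (13) and (F4). ∎

## 4. Proof of Theorem A

Call a ball $B(y,r)$, with $y\in K$ and $B(y,2r)\subset\Omega$, *regular* if $K\cap B(y,r)$ is a $C^{1,\alpha/2}$ hypersurface and (7) holds for all $z\in K\cap B(y,r)$ and $t\le r$. Every smaller ball centred on $K$ and contained in a regular ball is regular.

**Lemma 7.** *There is $c\in(0,1/4)$ such that, if $x\in K$, $B(x,r)\subset\Omega$ and $h(r)\le c$, then $B(y,cr)$ is regular for some $y\in K\cap B(x,r/2)$.*

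*Proof.* Otherwise there are almost-minimizers $(u_k,K_k)$ in $B_1$, with $0\in K_k$ and $h_k(1)\to0$, having no regular ball of radius $1/k$ centred in $B_{1/2}$. Along a subsequence, $K_k\to K$ locally in Hausdorff distance. By (F4), any weak limit of $\mathcal H\llcorner K_k$ is comparable to $\mathcal H\llcorner K$. So $K$ satisfies upper and lower density bounds.

On each component $O_i$ of $B_1\setminus K$, Korn's inequality gives rigid motions $a_k^i$ such that $u_k-a_k^i$ is bounded in $H^1_{\rm loc}(O_i)$. Subtracting a rigid motion from $u_k$, assume that $a_k^1=0$ and that $O_1$ meets $B_{1/2}$. After a diagonal extraction, each component is of one of two types:

- $u_k$ converges weakly in $H^1_{\rm loc}(O_i)$;
- $\|a_k^i\|\to\infty$ and $a_k^i/\|a_k^i\|\to b^i\ne0$.

Let $F$ be the union of the components of the first type. Put $u=\lim u_k$ on $F$ and $u=0$ elsewhere. Then $u\in GSBD^2$ and $S=B_{1/2}\cap(J_u\cup\partial^*F)\subset K$.

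*Suppose $\mathcal H(S)>0$.* The zero set of each $b^i$ has codimension at least two, and $K\setminus S$ has density zero a.e. on $S$. So there is $y\in S$ at which $K$ has an approximate tangent plane $\nu^\perp$ and every $b^i(y)\ne0$. By the lower density bound, this is a true tangent plane. Thus the flatness hypothesis of Theorem 2 holds for $K_k$ in $T=T(y,\rho,\nu)$, for small $\rho$ and then large $k$.

The closures of $T^\pm$ lie in components of $B_1\setminus K$ that do not depend on small $\rho$. At least one of these components is in $F$.

- If exactly one is, then $\inf_T|a_k^+-a_k^-|\to\infty$ for small $\rho$, because $b^i(y)\ne0$.
- If both are, then $y\in J_u$. By (M), $a_k^\pm$ approach the distinct traces $u^\pm(y)$ uniformly on $T$, as $k\to\infty$ and then $\rho\to0$.

In either case Theorem 2 applies for one fixed $\rho$ and all large $k$. It gives regular balls of fixed radius, a contradiction.

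*Suppose $\mathcal H(S)=0$.* Then $F$ has full measure in $B_{1/2}$, and $u\in H^1(B_{1/2})$ by (F2). Choose $\rho\in(1/4,1/2)$ such that $\partial B_\rho$ meets $K$ and every $K_k$ in null sets. Given $\theta>0$, choose $\zeta\in C_c^\infty(B_{1/2}\setminus K;[0,1])$ equal to $1$ on all of $\partial B_\rho$ except a set of measure at most $\theta$.

For large $k$, the map $v_k=u+\zeta(u_k-u)$ lies in $H^1(B_{1/2})$. Convexity, local strong $L^2$ convergence and lower semicontinuity give
$$\int_{B_\rho}Q(e(v_k))\le\int_{B_\rho}\big(\zeta Q(e(u_k))+(1-\zeta)Q(e(u))\big)+o(1)\le\int_{B_\rho}Q(e(u_k))+o(1).$$
Lemma 3 with empty crack yields $\limsup\mathcal H(K_k\cap B_\rho)\le\theta$. For small $\theta$ this contradicts (F4). ∎

Let $\Sigma$ be the set of points of $K$ that are centres of no regular ball. It is relatively closed. Let $\Sigma_t\supset\Sigma$ be the set of points of $K$ that are not centres of a regular ball of radius $t$. Fix a compact $A\subset\Omega$ and put
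$$m(r)=\mathcal H\{z\in K:\operatorname{dist}(z,\Sigma_t\cap A)<r\}.$$

Let $2t/c\le r\le r_0$, with $r_0$ small depending on $A$ and $h$. Take a maximal $2r$-separated set $x_1,\dots,x_N$ in $\Sigma_t\cap A$. Then $m(r)\le CNr^{n-1}$. By Lemma 7, each of the disjoint balls $B(x_i,r)$ contains a ball of radius $cr/4$, centred on $K$, at distance at least $cr/4$ from $\Sigma_t$. By (F4),
$$m(r)-m(cr/4)\ge c'm(r).$$
Iteration gives $m(t)\le C_At^\vartheta$, with $\vartheta\in(0,1/2]$ depending only on $n,Q,\alpha$. So $\Sigma\cap A$ is covered by $C_At^{\vartheta+1-n}$ balls of radius $2t$. This proves the dimension bound.

For a minimizer take $\alpha=1/2$. Cover the $\rho$-neighbourhood of $K\cap A$ by boundedly overlapping balls of radius $2\rho$ centred in $K\cap A$, and put $t=\sqrt\rho$. The balls centred in $\Sigma_t$ carry total elastic energy at most $Cm(t)$, by (F4). The others carry at most $C_A(\rho/t)^{1/2}$, by (7). The total is at most $C_A\rho^{\vartheta/2}$.

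Interior elliptic estimates and (F4) give $|e(u)|^2\le C/\operatorname{dist}(\cdot,K)$ near $K\cap A$. Summing over dyadic distances from $K$ shows that $e(u)\in L^p_{\rm loc}$ for every $p<2+\vartheta$. ∎

## 5. Proof of Theorem B

Let $(K_k)$ be cracks of bounded measure. Say that a countably rectifiable set $S\subset\Omega'\cap\overline\Omega$ is *carried* by $(K_k)$ if it is a countable union of sets $S_i$ of the following kind. There are $v_k\in\mathcal A$ with $J_{v_k}\subset K_k$ and $\sup_k\|e(v_k)\|_2<\infty$, converging a.e. to some $\bar v:\Omega'\to\mathbb R^n\cup\{\infty\}$, and $\bar v$ has distinct one-sided approximate limits at a.e. point of $S_i$.

This property is preserved by subsequences, by countable unions, and by enlarging the $K_k$. We also have:

**(J)** *Suppose $u_k\in g(t_k)+\mathcal A$, $t_k\to t$, $J_{u_k}\subset K_k$, and $u_k$ converges to $u$ as in (F3). Then $u\in g(t)+\mathcal A$, $\|u\|_Q\le\liminf\|u_k\|_Q$, and $J_u$ is carried by a subsequence.*

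Indeed, the exceptional set $A$ lies in $\Omega$, and $u=0$ on it. For the last assertion take $v_k=u_k-g(t_k)$. At a.e. point of $J_u$, the function $1_A$ has one-sided limits, and they are not both $1$. So $\bar v$ has either two distinct finite limits, or one finite and one infinite limit.

**Lemma 8.** *Let $S$ be carried by $(K_k)$. After passing to a subsequence, the following holds for a.e. $x\in S$, with normal $\nu$. For every $\delta\in(0,1/4)$, all small $r$, and then all large $k$, there is a set $E_k\subset T=T(x,2r,\nu)$ of finite perimeter with*
$$T\cap\{(y-x)\cdot\nu>\delta r\}\subset E_k\subset\{(y-x)\cdot\nu>-\delta r\},\qquad\mathcal H(T\cap\partial^*E_k\setminus K_k)\le\delta r^{n-1}.$$
*If $x\in\partial\Omega$, we may take $\nu$ to be the outer normal and $E_k\supset T\setminus\Omega$.*

*Proof.* By a diagonal argument it suffices to treat one $S_i$. Assume that $\mathcal H\llcorner K_k+|e(v_k)|^2dx$ converges weakly. The limit has finite upper $(n-1)$-density at $\mathcal H$-a.e. $x$.

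Let $b^\pm$ be the one-sided limits of $\bar v$ at such an $x$. Orient $\nu$ so that $b^+$ is finite; at boundary points, $b^+=0$ is the exterior value. Put $t_2=\min\{1,|b^+-b^-|/2\}$. Choose $t_1$ so small that, for small $r$ and large $k$, Lemma 1 gives sets $F_k=\{|v_k-b^+|<\theta_k\}$, with $\theta_k\in(t_1,t_2)$, satisfying
$$\mathcal H(T\cap\partial^*F_k\setminus K_k)\le\delta r^{n-1}/2.$$

Use coordinates with $x=0$ and $\nu=e_n$. By the definition of $b^\pm$,
$$\limsup_k|T\cap(F_k\triangle\{y_n>0\})|=o(r^n).$$
By Fubini's theorem, choose $s^\pm\in(\delta r/2,\delta r)$ such that the traces of $1_{F_k}$ at heights $s^+$ and $-s^-$ differ from $1$ and $0$, respectively, on total area at most $\delta r^{n-1}/2$. Set
$$E_k=T\cap(F_k\cup\{y_n>s^+\})\cap\{y_n>-s^-\}.$$
At a.e. boundary point, $T\setminus\Omega\subset F_k\cap\{y_n>-\delta r/2\}$ for small $r$. This gives the last assertion. ∎

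**Lemma 9 (jump transfer).** *Let $S$ be carried by $(K_k)$, let $\Gamma_0\subset K_k$ for all $k$, and put $\Gamma=\Gamma_0\cup S$.*

*(a) $\mathcal H(\Gamma)\le\liminf\mathcal H(K_k)$.*

*(b) For $v\in\mathcal A$ and $\delta>0$ there are $v_k\in\mathcal A$, along a subsequence, with*
$$\|e(v_k-v)\|_2\le\delta,\qquad\mathcal H(J_{v_k}\setminus K_k)\le\mathcal H(J_v\setminus\Gamma)+\delta.$$

*Proof.* (a) Along a subsequence realizing the lower limit, let $\mathcal H\llcorner K_k\rightharpoonup\mu$. In Lemma 8, $\partial^*E_k$ projects onto almost all of the disc. Hence $\mu(\overline B(x,(1+\delta)r))\ge(\kappa-\delta)r^{n-1}$. So $\mu$ has lower density at least one a.e. on $S$, and $\mu\ge\mathcal H\llcorner S$. Also $\mu\ge\mathcal H\llcorner\Gamma_0$. Thus $\mu\ge\mathcal H\llcorner\Gamma$.

(b) Choose an open $O$ with $S\subset O\subset\Omega'$ and $\|e(v)\|_{L^2(O)}\le\delta$. In the coordinates of Lemma 8, put
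$$R=D_r\times(-r-\delta r,r+\delta r),\qquad R^\pm=R\cap\{\pm y_n>\delta r\}.$$
For a.e. $x\in S$ and a.e. small $r$, Lemma 8 applies, $R\Subset O$, and
$$\mathcal H(S\cap R)\ge\kappa r^{n-1}/2,\quad\mathcal H(J_v\cap R^\pm)\le\delta r^{n-1},\quad\mathcal H((S\cup J_v)\cap\partial R)=0.$$
Moreover, $R\subset\Omega$ at interior points, and $R^+\cap\Omega=\emptyset$ at boundary points. By the Vitali–Morse covering theorem, finitely many such cylinders with disjoint closures cover $S$ up to measure $\delta$. Their radii satisfy $\sum r^{n-1}\le C\mathcal H(S)$.

In each cylinder apply (F2) on $R^\pm$, whose shape is fixed, to obtain $v^\pm$ and $\omega^\pm$. Extend $v^\pm$ to $R$ with $\|e(v^\pm)\|_{L^2(R)}\le C\|e(v)\|_{L^2(R)}$. At boundary points take $v^+=0$.

Define $v_k=v^+$ on $R\cap E_k$, $v_k=v^-$ on $R\setminus E_k$, and $v_k=v$ outside the cylinders. Then $v_k\in\mathcal A$ and $\|e(v_k-v)\|_2\le C\delta$. Inside $R$, the jump set of $v_k$ lies in $\partial^*E_k$. On $\partial R$, it lies in $\partial^*\omega^+\cup\partial^*\omega^-\cup\{|y_n|\le\delta r\}$. Hence
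$$\mathcal H(J_{v_k}\setminus K_k)\le\mathcal H(J_v\setminus\Gamma)+\delta+C\delta\mathcal H(S).$$
Since $\delta$ is arbitrary, (b) follows. ∎

**Discrete evolutions.** Put $t_i=i/k$ and $(u^0,K^0)=(u_0,\Gamma_0)$. Let $u^i$ minimize $\|w\|_Q^2+\mathcal H(J_w\cup K^{i-1})$ over $g(t_i)+\mathcal A$, and set $K^i=K^{i-1}\cup J_{u^i}$. A minimizer exists by (F3), (J) and Lemma 9(a). Each $(u^i,K^i)$ is stable at time $t_i$, so $\|u^i\|_Q\le\|g(t_i)\|_Q\le C$.

Let $(u_k(t),K_k(t))=(u^i,K^i)$ for $t\in[t_i,t_{i+1})$. Testing with $u^{i-1}+g(t_i)-g(t_{i-1})$ and summing gives
$$\|u_k(t)\|_Q^2+\mathcal H(K_k(t))\le\mathcal E(0)+2\int_0^t\langle u_k,\dot g\rangle_Q\,ds+o(1).\tag{14}$$
In particular, the cracks have bounded measure.

**Limit cracks.** Any sequence of cracks of bounded measure has a subsequence carrying a *maximal* set $S$, meaning one that contains every set carried by a further subsequence. To see this, choose nested subsequences carrying sets $S_j$, where $\mathcal H(S_j)$ is within $1/j$ of the supremum available along subsequences of the previous one. These suprema are finite by Lemma 9(a). The diagonal sequence carries $S=\bigcup S_j$. If a further subsequence carries $S'$, then $\mathcal H(S\cup S')\le\mathcal H(S_j)+1/j$ for every $j$, so $S'\subset S$.

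Apply this at all rational times $s$. The resulting sets $S(s)$ increase. For all but countably many $t$,
$$\bigcup_{s<t}S(s)=\bigcap_{s>t}S(s),$$
and this set is carried by $(K_k(t))$ and is maximal. One more diagonal extraction handles the remaining times. Put $\Gamma(t)=\Gamma_0\cup S(t)$. These cracks increase, and $\Gamma(0)=\Gamma_0$ by Lemma 9(a).

**Stability.** Fix $t$. From any subsequence extract a further one along which $\|u_k(t)\|_Q$ converges and $u_k(t)$ converges to some $u$ as in (F3). By (J) and maximality, $J_u\subset\Gamma(t)$.

Given $w=g(t)+v$ with $v\in\mathcal A$, test the discrete stability with $g(\lfloor kt\rfloor/k)+v_k$, where $v_k$ comes from Lemma 9(b). Letting $k\to\infty$ and then $\delta\to0$ gives
$$\|u\|_Q^2\le\lim_k\|u_k(t)\|_Q^2\le\|w\|_Q^2+\mathcal H(J_w\setminus\Gamma(t)).$$
So $(u,\Gamma(t))$ is stable. Taking $w=u$ shows that $e(u_k(t))\to e(u)$ strongly in $L^2(\Omega)$.

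The map $u$ minimizes $\|\cdot\|_Q$ on the affine space $\{w\in g(t)+\mathcal A:J_w\subset\Gamma(t)\}$. Therefore $e(u)$ is unique, and the whole sequence of strains converges. Let $u(t)$ be any such $u$, with $u(0)=u_0$. The map $t\mapsto e(u(t))$ is measurable, being a pointwise limit of step functions.

**Energy balance.** By (14), Lemma 9(a) and dominated convergence,
$$\mathcal E(t)\le\mathcal E(0)+2\int_0^t\langle u,\dot g\rangle_Q\,ds.$$
For $s<t$, test stability at time $s$ with $u(t)-g(t)+g(s)$:
$$\mathcal E(t)-\mathcal E(s)\ge2\langle u(t),g(t)-g(s)\rangle_Q-\|g(t)-g(s)\|_Q^2.$$
Thus $\mathcal E(t)+C\int_0^t\|\dot g\|_Q$ is nondecreasing, and $\mathcal E'(t)\ge2\langle u(t),\dot g(t)\rangle_Q$ a.e. The increment of a nondecreasing function is at least the integral of its derivative. This gives the reverse inequality and proves Theorem B. ∎
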